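# On the existence of mutually and cyclically catalytic branching in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mutually catalytic branching describes two diffusing populations, each of which branches in proportion to its collision local time with the other. The process was constructed on the line by Dawson and Perkins and, for small branching rates, in the plane by Dawson, Etheridge, Fleischmann, Mytnik, Perkins and Xiong. We settle the remaining dimensions: for $d\ge3$ no such process exists, whatever the rates and the nonzero initial states. Blath, Döring and Etheridge compared the total masses of two populations with a planar Brownian motion leaving a quadrant. Our proof makes this comparison in every small space–time box.

The same boxes also give an existence theorem. In $\mathbb R^3$, a finite network of catalytic populations started from bounded densities exists if and only if no two types catalyse each other. In particular, the cyclically catalytic super-Brownian motion of Fleischmann and Xiong with at least three types exists in dimensions two and three for all branching rates.

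*AMS subject classifications.* Primary 60K35; secondary 60J68, 60G57.

*Key words and phrases.* Mutually catalytic branching, cyclically catalytic branching, collision local time, exit time, critical dimension.

## 1. Introduction

In 1998, Dawson and Perkins [7] constructed two populations on the real line, each branching at a rate proportional to the density of the other. The densities solve
$$\frac{\partial}{\partial t}X^k_t(x)=\frac12\Delta X^k_t(x)+\sqrt{\gamma X^1_t(x)X^2_t(x)}\,\dot W^k_t(x),\qquad k=1,2,\tag{1.1}$$
with independent white noises. Uniqueness in law is due to Mytnik [13]. On $\mathbb R^d$ with $d\ge2$, the pointwise product in (1.1) has to be replaced by a collision local time, a notion that goes back to Barlow, Evans and Perkins [1]. We formulate the resulting martingale problem for any finite number of types.

Fix $K\ge2$, diffusion constants $\sigma_1,\dots,\sigma_K>0$, and a nonnegative $K\times K$ matrix $\gamma=(\gamma_{kl})$ with zero diagonal. Let $p_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}$ and $p^k_t=p_{\sigma_k^2t}$. Convolution with these kernels is denoted by $P_t$ and $P^k_t$. Write $M_F$ for the finite measures on $\mathbb R^d$ with the weak topology, and $C_b^\infty$ for the smooth functions that are bounded together with all derivatives.

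An *increasing process* is a continuous adapted $M_F$-valued process $\Lambda$ with $\Lambda(0)=0$ such that $t\mapsto\Lambda(t,\varphi)$ is nondecreasing for $\varphi\ge0$. We identify it with a random measure on $\mathbb R_+\times\mathbb R^d$.

For continuous adapted $M_F$-valued processes $X^1,\dots,X^K$ with deterministic initial states $\mu_1,\dots,\mu_K$, put
$$M^k_t(\varphi)=X^k_t(\varphi)-\mu_k(\varphi)-\frac{\sigma_k^2}{2}\int_0^tX^k_s(\Delta\varphi)\,ds,\qquad\varphi\in C_b^\infty,\tag{1.2}$$
$$L^\delta_{kl}(t,\varphi)=\int_0^t\!\!\int\varphi(x)\,P^k_\delta X^k_s(x)\,P^l_\delta X^l_s(x)\,dx\,ds,\qquad\varphi\in C_b.\tag{1.3}$$
An increasing process $L_{kl}$ is the *collision local time* of $X^k$ and $X^l$ if $L^\delta_{kl}(t,\varphi)\to L_{kl}(t,\varphi)$ in probability as $\delta\downarrow0$, for all $t\ge 0$ and $\varphi\in C_b$.

**Definition 1.1.** The process $X=(X^1,\dots,X^K)$ solves the catalytic branching network $\mathrm{CBN}(\gamma)_\mu$ if $L_{kl}$ exists whenever $\gamma_{kl}>0$, and the processes (1.2) are local martingales with
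$$[M^k(\varphi),M^l(\varphi')]_t=\mathbf 1_{\{k=l\}}\sum_j\gamma_{kj}L_{kj}(t,\varphi\varphi').\tag{1.4}$$

**Convention 1.2.** Type $l$ *catalyses* type $k$ if $\gamma_{kl}>0$. Two types that catalyse each other form a *mutual pair*. The initial state $\mu$ is *regular* if every $\mu_k$ is nonzero, finite and has a bounded density. We write $m_k(t,x)=P^k_t\mu_k(x)$.

Nonspatial networks of this kind were studied in [8]. In space, three cases have received most of the attention.

**Example 1.** *Mutually catalytic branching:* $K=2$ and $\gamma_{12},\gamma_{21}>0$. Dawson, Etheridge, Fleischmann, Mytnik, Perkins and Xiong [3, 4] constructed the symmetric model in the plane when the branching rate is small compared with the diffusion constant. Uniqueness is treated in [6]. The *symbiotic* model with correlation $\varrho\in[-1,1]$, introduced on the line by Etheridge and Fleischmann [10], keeps the quadratic variations and prescribes
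$$[M^1(\varphi),M^2(\varphi')]_t=\varrho\sqrt{\gamma_{12}\gamma_{21}}\,L_{12}(t,\varphi\varphi').\tag{1.5}$$

**Example 2.** *Cyclically catalytic branching:* $K\ge3$, and $\gamma_{kl}>0$ exactly when $l=k+1$ modulo $K$. Fleischmann and Xiong [11] constructed this process for $d=1$. Recent well-posedness results concern the nonspatial diffusion [17] and function-valued equations with mutation and immigration [18].

**Example 3.** *One-way catalysis:* $K=3$, and only $\gamma_{12}$ and $\gamma_{23}$ are positive. Type 3 follows the heat flow, type 2 is a super-Brownian motion, and type 1 branches on type 2. With Lebesgue measure in the role of type 3, this is the model of Dawson and Fleischmann [5], which is nondegenerate for $d\le3$. Their construction samples the catalyst first, which is impossible when the network has a cycle.

These results raise two questions. Does mutually catalytic branching exist for $d\ge3$? Can a longer catalytic cycle be constructed for any $d\ge 2$? To our knowledge both have remained open. We show that the answer to the first is no and that the answer to the second is yes.

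Our starting point is an idea of Blath, Döring and Etheridge [2], who built on [7]. The total masses of a symbiotic branching process form a time-changed planar Brownian motion. Since masses are nonnegative, the clock cannot run past the exit time $\tau$ of the quadrant. Spitzer's exponent [15] for $\tau$ then gives bounds in which the branching rate does not appear; see also [9].

This independence of the rate lets us use the idea at arbitrarily small scales, where for $d\ge3$ the effective rate diverges. We apply it to a separate pair of martingales in each parabolic box, after extending it to martingales with different clocks. The logarithm in the resulting estimate has a counterpart in the logarithmic Green function of Klenke and Mytnik [12].

Two further tools are borrowed. Our moment recursion is the coloured particle duality of [3, 10], written out with Itô's formula. For $\varrho\neq0$ we use a Tanaka formula of the type introduced in [1].

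**Remark 1.3.** This paper is about existence. We make no claim about uniqueness or the Markov property of the processes constructed below.

Section 2 states the results, and Section 3 collects the martingales we use. Nonexistence for two types is proved in Section 4. Section 5 contains the moment estimates for networks, which are applied in Section 6.

## 2. Results

### 2.1. Two types

The first theorem answers the existence question for mutually catalytic branching in higher dimensions.

**Theorem 2.1.** *Let $K=2$, let $\gamma_{12},\gamma_{21},\sigma_1,\sigma_2>0$, and let $\mu_1,\mu_2$ be arbitrary nonzero finite measures.*

(i) *If $d\ge3$, the mutually catalytic martingale problem has no solution.*

(ii) *If $d\ge2$ and $\varrho\ne0$, the symbiotic martingale problem has no solution.*

Part (ii) comes from a divergent term that is proportional to $\varrho$. This term is absent in (i). The reason for (i) is a general restriction on where populations can branch, which does not involve collision local times.

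**Definition 2.2.** A *branching system* is a family of continuous adapted $M_F$-valued processes $X^1,\dots,X^K$ with deterministic initial states, together with increasing processes $\Lambda_1,\dots,\Lambda_K$, such that the processes (1.2) are local martingales with
$$[M^k(\varphi),M^l(\varphi')]_t=\mathbf 1_{\{k=l\}}\Lambda_k(t,\varphi\varphi').$$

The measures $\Lambda_k$ may depend on the past of all types in any way.

**Theorem 2.3.** *For every branching system in dimension $d\ge3$, the measures $\Lambda_1,\dots,\Lambda_K$ on $\mathbb R_+\times\mathbb R^d$ are almost surely pairwise singular.*

**Remark 2.4.** The restriction on $d$ is sharp, since $\Lambda_1=\Lambda_2\neq0$ for the processes of [7] and [3]. The deduction of Theorem 2.1(i) uses only that both branching measures are positive multiples of $L_{12}$, and that two nonzero heat flows have nonzero collision local time. It therefore also applies if (1.3) is averaged over $\delta$ before passing to the limit.

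### 2.2. Networks in dimensions two and three

In a cycle of length at least three, different types branch according to different collision local times, so Theorem 2.3 causes no immediate contradiction. In $\mathbb R^3$, mutual pairs are in fact the only obstruction.

**Theorem 2.5.** *Let $\mu$ be regular.*

(i) *If $d\in\{2,3\}$ and $\gamma$ has no mutual pair, then $\mathrm{CBN}(\gamma)_\mu$ has a solution. For every solution, all $k\ne l$, $t\ge0$ and $\varphi\in C_b$, the variables $L^\delta_{kl}(t,\varphi)$ converge in $L^{3/2}$ to a limit with mean*
$$\int_0^t\!\!\int\varphi(x)\,m_k(s,x)\,m_l(s,x)\,dx\,ds.$$

(ii) *If $d=3$ and $\gamma$ has a mutual pair, then $\mathrm{CBN}(\gamma)_\mu$ has no solution.*

Thus a catalytic cycle in $\mathbb R^3$ exists exactly when it has at least three types. Unlike the planar construction in [3], part (i) needs no smallness of the rates.

The construction in [3] rests on fourth moments. We use third moments only, because without mutual pairs their recursion terminates.

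The following count, made rigorous in Section 5, explains the role of the dimension. Let $l$ catalyse $k$, and let $h_k,h_l$ be their densities averaged over a ball of radius $r$. For $d\ge3$ the recursion gives
$$\mathbb E[h_kh_l^2]\lesssim r^{2-d},\qquad \mathbb E[h_k^2h_l]\lesssim r^{4-2d}.$$
A parabolic box carries collision mass of about $r^{d+2}h_kh_l$, and there are $r^{-d-2}$ boxes per unit of space–time volume. By the Cauchy–Schwarz inequality, the $3/2$-moments of these masses add up to at most a multiple of $r^{4-d}$.

### 2.3. Networks in dimensions four and higher

The conclusion of Theorem 2.5(i) fails for $d\geq 4$.

**Proposition 2.6.** *Let $d\ge4$, let $\mu$ be regular, and suppose that $\gamma_{kl}\gamma_{lj}>0$ for some $k,l,j$. Then $\mathrm{CBN}(\gamma)_\mu$ has no solution for which all collision local times in (1.4) are limits in $L^{3/2}$.*

In the remaining networks no catalyst is itself catalysed. The catalysts then follow the heat flow, and the other types are ordinary super-Brownian motions with deterministic rates.

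For two types, Theorem 2.1 removes the integrability assumption from Proposition 2.6. We have not been able to remove it for longer cycles.

**Conjecture 2.7.** *For $d\ge4$ and regular $\mu$, the cyclically catalytic martingale problem has no solution.*

## 3. Basic properties

### 3.1. Green function representation

Let $X$ be a branching system. Each $M^k$ extends to a local martingale measure in the sense of Walsh [16]. For predictable $F$, the integral $\iint F\,dM^k$ has quadratic variation $\iint F^2d\Lambda_k$ whenever the latter is finite. Integrals against different types are orthogonal. For $f\in C_b^\infty$ and $u\le a$,
$$X^k_u(P^k_{a-u}f)=\mu_k(P^k_af)+\int_0^u\!\!\int P^k_{a-s}f(y)\,M^k(ds,dy).\tag{3.1}$$

See [14, Section II.5] for these standard facts. The arguments there use only the martingale problem, once the process is stopped when $\sum_k(X^k_t(1)+\Lambda_k(t,1))$ reaches a large level. After the same stopping, the stochastic Fubini theorem [16, Theorem 2.6] applies to bounded integrands and finite parameter measures, which covers every use below. Formula (3.1) concerns a single type, so it also holds for the symbiotic model.

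For $f\ge0$, we call the process (3.1), stopped at time $a$, an *observable of type $k$*. It is a nonnegative local martingale. If $\xi$ is an observable, then $\xi_0$ denotes its initial value, and inside expectations $\xi$ denotes its final value $X^k_a(f)$. Brackets inside expectations are also taken at their final values. The main example is
$$N^k_u(t,x)=P^k_{t-u}X^k_u(x)=m_k(t,x)+\int_0^u\!\!\int p^k_{t-s}(x-y)\,M^k(ds,dy),\tag{3.2}$$
stopped at some $a<t$.

**Lemma 3.1.** (a) *If $\xi^1,\dots,\xi^n$ are observables of distinct types, then $\mathbb E[\prod_i\xi^i]\le\prod_i\xi^i_0$.*

(b) *Let $\xi$ be an observable of type $k$ which is a martingale, and let $\eta,\eta'$ be observables of type $l\ne k$. Then*
$$\mathbb E[\xi\eta\eta']\le\xi_0\eta_0\eta_0'+\mathbb E\big[\xi\,[\eta,\eta']\big].$$

(c) *Suppose that $\Lambda_j(t,1)\in L^{3/2}$ for all $j$ and $t$. Then all observables are $L^3$-martingales, and equality holds in* (b), *and in* (a) *for $n\le3$.*

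*Proof.* By orthogonality, the product in (a) is a nonnegative local martingale.

In (b), the process $[\eta,\eta']$ is nondecreasing because the integrands in (3.1) are nonnegative. Moreover,
$$\xi_u\eta_u\eta'_u-\int_0^u\xi_s\,d[\eta,\eta']_s$$
is a local martingale. Localise, and apply Fatou's lemma and monotone convergence. Since $\xi$ is a martingale, $\mathbb E\int\xi_s\,d[\eta,\eta']_s=\mathbb E[\xi\,[\eta,\eta']]$. This gives (b).

In (c), the Burkholder–Davis–Gundy inequality puts the supremum of each observable in $L^3$. Both local martingales above then have integrable suprema. ∎

### 3.2. Lagged collision measures

Let $\mu$ be regular, and let $b$ be a bound for its densities, so that $m_k\le b$. We will use a time-shifted version of (1.3):
$$I^\delta_{kl}(ds,dx)=N^k_{(s-\delta)^+}(s,x)\,N^l_{(s-\delta)^+}(s,x)\,ds\,dx.\tag{3.3}$$
On $[0,\delta]\times\mathbb R^d$ this measure is deterministic, with density $m_km_l$. Write $I^\delta_{kl}(t,\varphi)$ for the integral of $\varphi$ over $[0,t]\times\mathbb R^d$. Then
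$$I^\delta_{kl}(t+\delta,\varphi)=I^\delta_{kl}(\delta,\varphi)+L^\delta_{kl}(t,\varphi),\qquad|I^\delta_{kl}(\delta,\varphi)|\le b\,\mu_k(1)\|\varphi\|_\infty\,\delta.\tag{3.4}$$

Call a function $\psi(s,x)$ *admissible* if, for some $a$, it is bounded and continuous on $[0,a]\times\mathbb R^d$ and vanishes for $s>a$.

**Lemma 3.2.** *If $L_{kl}$ exists, then $I^\delta_{kl}(\psi)\to L_{kl}(\psi)$ in probability for every admissible $\psi$. If $L_{kl}$ is a limit in $L^{3/2}$, this convergence also holds in $L^{3/2}$.*

*Proof.* For $\varphi\ge0$ the functions $L^\delta_{kl}(\cdot,\varphi)$ are monotone and their limit is continuous. Hence (3.4) gives $I^\delta_{kl}(t,\varphi)\to L_{kl}(t,\varphi)$ in probability.

Every sequence $\delta_n\downarrow0$ has a subsequence along which this holds almost surely, simultaneously for rational $t$, for $t=a$, and for $\varphi$ in a countable convergence determining class. Along that subsequence the measures converge weakly on $[0,a]\times\mathbb R^d$. This proves the first claim.

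For the second, (3.4) gives $|I^\delta_{kl}(\psi)|\le\|\psi\|_\infty(L^\delta_{kl}(a,1)+b\mu_k(1)\delta)$. The $3/2$-powers of the right-hand side are uniformly integrable along any sequence $\delta_n\downarrow 0$. ∎

## 4. Nonexistence for two types

### 4.1. The exit time from a quadrant with unequal clocks

In [2] the two martingales have the same quadratic variation, and a single time change turns them into a planar Brownian motion. Our martingales need not have the same clock. For orthogonal martingales, the time during which both clocks run is still dominated by the exit time.

Let $\tau$ be the exit time from $(0,\infty)^2$ of a standard planar Brownian motion, started at $(x,y)$ under $P^{x,y}$.

**Lemma 4.1.** *Let $U,V$ be nonnegative continuous local martingales on $[0,t]$ with $U_0=x$, $V_0=y$ and $[U,V]=0$. Let $A$ be continuous, adapted and nondecreasing, with $A_0=0$, $dA\le d[U]$ and $dA\le d[V]$. Then, for $\lambda>0$,*
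$$\mathbb P[A_t>\lambda]\le P^{x,y}[\tau>\lambda]\le\frac{2xy}{\pi\lambda}.$$

*Proof.* Let
$$f(z,s)=\sqrt{\frac{2}{\pi s}}\int_0^ze^{-w^2/2s}\,dw.$$
For $z\geq0$ this is the probability that a Brownian motion started at $z$ stays positive up to time $s$. Hence $P^{x,y}[\tau>\lambda]=f(x,\lambda)f(y,\lambda)$, and the second inequality follows. Also $\partial_sf=\frac12\partial_z^2f$, and $\partial_z^2f\le0$ for $z\ge0$.

Fix $\eta>0$ and let $S=t\wedge\inf\{u:A_u\ge\lambda\}$. For $u\le S$ put $s_u=\lambda+\eta-A_u$ and
$$G_u=f(U_u,s_u)f(V_u,s_u).$$
By Itô's formula and orthogonality, the finite variation part of $dG$ is
$$\tfrac12\,\partial_z^2f(U,s)\,f(V,s)\,(d[U]-dA)+\tfrac12\,f(U,s)\,\partial_z^2f(V,s)\,(d[V]-dA)\le0.$$
Since $0\le G\le1$, we obtain $\mathbb E[G_S]\le f(x,\lambda+\eta)f(y,\lambda+\eta)$.

On $\{A_t>\lambda\}$ we have $A_S=\lambda$. On this event also $U_SV_S>0$, because a nonnegative local martingale stays at zero once it gets there, and $A$ could then no longer increase. So on this event $G_S=f(U_S,\eta)f(V_S,\eta)\to1$ as $\eta\downarrow0$. Fatou's lemma completes the proof. ∎

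### 4.2. Proof of Theorem 2.3

Fix $k\ne l$. Let $\Lambda=\Lambda_k\wedge\Lambda_l$ be the largest measure dominated by both. Its restriction to $[0,t]\times\mathbb R^d$ is a measurable function of the restrictions of $\Lambda_k$ and $\Lambda_l$, so $\Lambda$ is an increasing process. We must show that $\Lambda=0$. It is enough to show that $\Lambda(D)=0$ almost surely for $D=(t_0,t_0+1]\times B_0$, where $t_0>0$ and $B_0$ is a half-open unit cube.

Let $r=1/n$ with $n\ge2$. Divide $D$ into $r^{-d-2}$ boxes $Q=(t-r^2,t]\times B$, where $B$ is a cube of side $r$ with centre $x$. For one such box, put
$$U_u=N^k_u(t+r^2,x),\qquad V_u=N^l_u(t+r^2,x),\qquad u\le t.$$
These are orthogonal nonnegative local martingales. Their initial values are at most $Ct_0^{-d/2}$.

For $(u,y)\in Q$ we have $t+r^2-u\in[r^2,2r^2]$ and $|x-y|\le\sqrt d\,r$. Hence both kernels in (3.2) are at least $cr^{-d}$ on $Q$, with $c>0$ depending only on $d,\sigma_k,\sigma_l$. Lemma 4.1 therefore applies with
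$$A_u=c^2r^{-2d}\,\Lambda\big(Q\cap([0,u]\times\mathbb R^d)\big).$$
It yields
$$\mathbb P[\Lambda(Q)>\lambda]\le\frac{Cr^{2d}}{\lambda},\qquad\lambda>0,$$
with $C$ independent of $r$ and $Q$. Integration over $\lambda\in(0,1)$ gives
$$\mathbb E[\Lambda(Q)\wedge1]\le r^{2d}+Cr^{2d}\int_{r^{2d}}^1\frac{d\lambda}{\lambda}\le C'r^{2d}\log(1/r).$$
The function $z\mapsto z\wedge1$ is subadditive, so
$$\mathbb E[\Lambda(D)\wedge1]\le C'r^{d-2}\log(1/r).$$
For $d\ge3$ the right-hand side tends to zero with $r$. ∎

### 4.3. Proof of Theorem 2.1

Suppose that a solution exists.

*Step 1. It suffices to show that $L_{12}=0$.* In that case both martingale measures vanish, and (3.1) gives $X^k_t(dx)=m_k(t,x)\,dx$ for $t>0$. For $\delta<1/2$ it follows that
$$L^\delta_{12}(1,1)\ge\int_{1/2}^1\!\int m_1(s,x)m_2(s,x)\,dx\,ds>0.$$
This contradicts $L_{12}=0$.

*Step 2. Proof of* (i). The solution is a branching system with $\Lambda_1=\gamma_{12}L_{12}$ and $\Lambda_2=\gamma_{21}L_{12}$. By Theorem 2.3 these measures are singular, so $L_{12}=0$.

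*Step 3. Proof of* (ii). Let $q_a=p_{(\sigma_1^2+\sigma_2^2)a}$. For $\delta<1$ put
$$g_\delta=\int_\delta^1q_a\,da,\qquad Z^\delta_t=\iint g_\delta(y-z)\,X^1_t(dy)X^2_t(dz).$$
We have $\frac12(\sigma_1^2+\sigma_2^2)\Delta g_\delta=q_1-q_\delta$, and
$$L^\delta_{12}(t,1)=\int_0^t\!\iint q_\delta(y-z)\,X^1_s(dy)X^2_s(dz)\,ds.\tag{4.1}$$
Write $g_\delta$ as a Fourier integral, apply Itô's product rule to each frequency, and use the stochastic Fubini theorem. With $\beta=\varrho\sqrt{\gamma_{12}\gamma_{21}}\neq0$, this gives
$$\begin{aligned}Z^\delta_t={}&Z^\delta_0+L^1_{12}(t,1)-L^\delta_{12}(t,1)+\beta g_\delta(0)L_{12}(t,1)\\&+\int_0^t\!\!\int g_\delta*X^2_s\,dM^1+\int_0^t\!\!\int g_\delta*X^1_s\,dM^2.\end{aligned}\tag{4.2}$$

Since $d\ge2$, we have $g_\delta(0)\to\infty$ as $\delta\downarrow0$. The functions $g_\delta/g_\delta(0)$ take values in $[0,1]$ and converge pointwise to $\mathbf 1_{\{0\}}$. Divide (4.2) by $g_\delta(0)$ and let $\delta\downarrow0$.

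The terms $L^1_{12}(t,1)$ and $L^\delta_{12}(t,1)$ disappear, since they are bounded in probability. The normalised stochastic integrands converge pointwise and are bounded by the total masses. So the stochastic integrals converge to a continuous local martingale $Y$ with $Y_0=0$. With $Z_t=\sum_yX^1_t(\{y\})X^2_t(\{y\})$, we obtain for each $t$, almost surely,
$$Z_t=Z_0+Y_t+\beta L_{12}(t,1).\tag{4.3}$$

By (4.1), $q_\delta(0)\int_0^tZ_s\,ds\le L^\delta_{12}(t,1)$. Hence, almost surely, $Z_s=0$ for almost every $s$. By Fubini's theorem and continuity, the right-hand side of (4.3) vanishes identically. Then $Y$ has finite variation, so $Y=0$. It follows that $L_{12}(\cdot,1)$ is constant, and therefore zero. ∎

## 5. Moments

Throughout this section $d\in\{2,3\}$, the initial state is regular, and $\gamma$ has no mutual pair. Fix $T\ge1$. Constants may depend on $T,d,\sigma,\gamma$ and $\mu$. They do not depend on the parameters $\varepsilon,\delta$ or on the choice of a solution. We often use
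$$p^k_t(x)\le Ct^{-3/2},\qquad 0<t\le T.\tag{5.1}$$

### 5.1. Approximating systems

Let $\varepsilon\in(0,1/4]$. For $s\ge\varepsilon$ put $s_\varepsilon=(\lfloor s/\varepsilon\rfloor-1)\varepsilon$, so that $\varepsilon\le s-s_\varepsilon<2\varepsilon$. The *$\varepsilon$-system* is a branching system started at $\mu$ with
$$\Lambda_k=\sum_l\gamma_{kl}J^\varepsilon_{kl},\qquad J^\varepsilon_{kl}(ds,dy)=\mathbf 1_{\{s\ge\varepsilon\}}N^l_{s_\varepsilon}(s,y)\,X^k_s(dy)\,ds.$$

It is built one time interval at a time. On $[0,\varepsilon]$ all types follow the heat flow. Given the process up to time $j\varepsilon$, with $j\ge1$, the function
$$(s,y)\mapsto\sum_l\gamma_{kl}N^l_{(j-1)\varepsilon}(s,y)$$
is known, bounded and continuous on $[j\varepsilon,(j+1)\varepsilon]\times\mathbb R^d$. On this interval we run conditionally independent super-Brownian motions with these branching rates. Super-Brownian motion with a bounded continuous branching rate exists by [14, Theorem II.5.1], applied to the space–time motion.

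In the rest of this section, $X$ is either an arbitrary solution of $\mathrm{CBN}(\gamma)_\mu$ or an $\varepsilon$-system. For $\gamma_{kl}>0$ we write $R_{kl}$ for $L_{kl}$ in the first case and for $J^\varepsilon_{kl}$ in the second. Thus $\Lambda_k=\sum_l\gamma_{kl}R_{kl}$ in both cases.

**Lemma 5.1.** *Let $\gamma_{kl}>0$, let $W\ge0$ be a random variable, and let $w\ge0$ be a Borel function on $[0,a_0]$. Suppose that*
$$\mathbb E[W\xi N^l_a(t,x)]\le w(s)\,\xi_0$$
*for all $0\le a<t\le s\le a_0$, all $x$, and all observables $\xi$ of type $k$. Then, for admissible $\psi\ge0$ vanishing after time $a_0$,*
$$\mathbb E[WR_{kl}(\psi)]\le\iint w(s)\,\psi(s,y)\,m_k(s,y)\,dy\,ds.$$

*Proof.* For a solution, take $a=(s-\delta)^+$, $t=s$, $x=y$ and $\xi=N^k_a(s,y)$. Integration against $\psi$ gives the bound with $I^\delta_{kl}$ in place of $R_{kl}$. Now apply Lemma 3.2 and Fatou's lemma.

For an $\varepsilon$-system, put $f_{s,x}(y)=\psi(s,y)\,p^l_{\varepsilon/2}(y-x)$. The semigroup property gives
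$$J^\varepsilon_{kl}(\psi)=\int_\varepsilon^\infty\!\!\int X^k_s(f_{s,x})\,N^l_{s_\varepsilon}(s-\varepsilon/2,x)\,dx\,ds.$$
By smoothing and Fatou's lemma, the hypothesis extends to $\xi=X^k_s(f)$ with $f\ge0$ bounded and continuous. Apply it under the integral, and use $\int f_{s,x}(y)\,dx=\psi(s,y)$. ∎

### 5.2. Mixed third moments

**Proposition 5.2.** *We have $\mathbb E[\Lambda_k(T,1)]\le C$, and all observables are square-integrable martingales. For $k\ne l$, $0<\delta\le t\le T$ and $a,a'\in[0,t-\delta]$,*
$$\mathbb E\Big[\big(N^k_a(t,x)N^l_{a'}(t,x)\big)^{3/2}\Big]\le C\delta^{-3/4}\big(m_k(t,x)+m_l(t,x)\big).\tag{5.2}$$

*Proof.* *Step 1.* Let $\gamma_{kl}>0$. Let $W$ be either the constant $1$ or an observable whose type is neither $k$ nor $l$. By Lemma 3.1(a), Lemma 5.1 applies with $w=bW_0$. Hence, for admissible $\psi\ge0$,
$$\mathbb E[WR_{kl}(\psi)]\le bW_0\iint\psi\,m_k\,dy\,ds.\tag{5.3}$$
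The choice $W=1$ proves the first two assertions.

*Step 2.* Let $k\ne l$ with $\gamma_{lk}=0$, and let $\xi$ be an observable of type $k$. Every measure $R_{lj}$ occurring in $\Lambda_l$ has $j\ne k$, so (5.3) applies to it with $W=\xi$. For $a<t\le T$ and $a'<t'\le T$, Lemma 3.1(b) gives
$$\mathbb E[\xi N^l_a(t,x)N^l_{a'}(t',x')]\le C\xi_0\Big(1+\int_0^{a\wedge a'}\!\!\!\int p^l_{t-v}(x-y)\,p^l_{t'-v}(x'-y)\,dy\,dv\Big).$$
Bound the first kernel by (5.1) and integrate the second. We obtain
$$\mathbb E[\xi N^l_a(t,x)N^l_{a'}(t',x')]\le C\xi_0\,(t-a\wedge a')^{-1/2}.\tag{5.4}$$

*Step 3.* Let $k\ne l$ be arbitrary and let $a,a'<t\le T$. We claim that, for admissible $\psi\ge0$ vanishing after time $a$,
$$\mathbb E[N^l_{a'}(t,x)\Lambda_k(\psi)]\le C\iint(t-s)^{-1/2}\,\psi(s,y)\,m_k(s,y)\,dy\,ds.\tag{5.5}$$
The terms $R_{kj}$ of $\Lambda_k$ with $j\ne l$ are covered by (5.3). The term $R_{kl}$ is present only if $\gamma_{kl}>0$. In that case $\gamma_{lk}=0$, because there is no mutual pair. By (5.4), Lemma 5.1 then applies with $W=N^l_{a'}(t,x)$ and $w(s)=C(t-s)^{-1/2}$. This proves (5.5).

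Take $\psi(s,y)=\mathbf 1_{\{s\le a\}}\,p^k_{t-s}(x-y)^2$. Lemma 3.1(b), (5.5) and (5.1) give
$$\begin{aligned}\mathbb E[N^k_a(t,x)^2N^l_{a'}(t,x)]&\le b^2m_k(t,x)+C\int_0^a(t-s)^{-2}\int p^k_{t-s}(x-y)\,m_k(s,y)\,dy\,ds\\&\le C\,(t-a)^{-1}m_k(t,x).\end{aligned}\tag{5.6}$$

*Step 4.* The claim (5.2) is symmetric in $k$ and $l$, so we may assume $\gamma_{lk}=0$. Abbreviate the two factors by $N^k$ and $N^l$. By the Cauchy–Schwarz inequality, (5.6) and (5.4),
$$\mathbb E[(N^kN^l)^{3/2}]\le\mathbb E[(N^k)^2N^l]^{1/2}\,\mathbb E[N^k(N^l)^2]^{1/2}\le C\delta^{-1/2}\delta^{-1/4}m_k(t,x).\qquad∎$$

### 5.3. Convergence of the collision measures

We return to the boxes of Section 4.2. The contribution of a box is again controlled by a pair of martingales (3.2), now through their product.

Let $\delta\in(0,T]$. For $u\in((j-1)\delta,j\delta]$ and $n\in\{0,1,2\}$, put
$$\theta_n(u)=u\wedge((j-n)\delta)^+.$$
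In particular $\theta_0(u)=u$. The cases $n=1,2$ account for the delay in the $\varepsilon$-system.

**Lemma 5.3.** *Let $k\ne l$ and $c_0>0$. For $\delta\in(0,T]$ and $n\in\{0,1,2\}$,*
$$\mathbb E\Big[\Big(\int_0^T\!\!\int\big(\delta\,P_{c_0\delta}X^l_{\theta_n(u)}(y)\big)^2\Lambda_k(du,dy)\Big)^{3/4}\Big]\le C\delta^{1/4},$$
*where $C$ may also depend on $c_0$.*

*Proof.* Choose $c\ge1$ with $c\sigma_l^2\ge2c_0$, and put $t_j=(j+c)\delta$. For $1\le j\le\lceil T/\delta\rceil$ and $x\in\sqrt\delta\,\mathbb Z^d$, let $Q_{j,x}$ be the product of $((j-1)\delta,j\delta]$ and the half-open cube of side $\sqrt\delta$ centred at $x$.

For $(u,y)\in Q_{j,x}$, both $t_j-u$ and $t_j-\theta_n(u)$ lie in $[c\delta,(c+2)\delta]$. Also $|x-y|^2\le d\delta$, so $|x-z|^2\le2|y-z|^2+2d\delta$ for all $z$. It follows that
$$p_{c_0\delta}(y-z)\le C\,p^l_{t_j-\theta_n(u)}(x-z),\qquad1\le C\delta^{d/2}\,p^k_{t_j-u}(x-y).\tag{5.7}$$

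Define
$$\Pi^{j,x}_u=N^k_u(t_j,x)\,N^l_{u\wedge((j-n)\delta)^+}(t_j,x),\qquad u\le j\delta.$$
This is a product of orthogonal square-integrable martingales, hence a martingale. By (5.7) and orthogonality,
$$\begin{aligned}\iint_{Q_{j,x}}\big(\delta P_{c_0\delta}X^l_{\theta_n(u)}(y)\big)^2\Lambda_k(du,dy)&\le C\delta^{d+2}\int_{(j-1)\delta}^{j\delta}N^l_{\theta_n(u)}(t_j,x)^2\,d[N^k(t_j,x)]_u\\&\le C\delta^{d+2}\,[\Pi^{j,x}]_{j\delta}.\end{aligned}$$

Apply the inequalities of Burkholder–Davis–Gundy and Doob, and then (5.2) with time horizon $(c+2)T$. This gives
$$\mathbb E\big[[\Pi^{j,x}]_{j\delta}^{3/4}\big]\le C\,\mathbb E\big[(\Pi^{j,x}_{j\delta})^{3/2}\big]\le C\delta^{-3/4}\big(m_k(t_j,x)+m_l(t_j,x)\big).$$

For $t\ge\delta$ and any type $i$, we have $\sum_{x\in\sqrt\delta\mathbb Z^d}p^i_t(x-y)\le C\delta^{-d/2}$ uniformly in $y$. Hence $\sum_xm_i(t_j,x)\le C\delta^{-d/2}$. There are at most $2T/\delta$ values of $j$. Since $z\mapsto z^{3/4}$ is subadditive, the expectation in the lemma is at most
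$$C\,\delta^{3(d+2)/4}\,\delta^{-3/4}\,\delta^{-d/2}\,\delta^{-1}=C\delta^{(d-1)/4}\le C'\delta^{1/4}.\qquad∎$$

**Proposition 5.4.** *Let $k\ne l$. Let $\psi(s,x)=e(s)\varphi(x)$, where $e$ is Borel with $|e|\le\mathbf 1_{[0,T]}$, and $\varphi\in C_b$ with $|\varphi|\le1$.*

(i) *For $0<\delta\le T$ and $\delta'\in[\delta/2,\delta]$,*
$$\|I^{\delta'}_{kl}(\psi)-I^\delta_{kl}(\psi)\|_{L^{3/2}}\le C\delta^{1/6}.$$

(ii) *For the $\varepsilon$-system and $2\varepsilon\le\delta\le T$,*
$$\|J^\varepsilon_{kl}(\psi)-I^\delta_{kl}(\psi)\|_{L^{3/2}}\le C\delta^{1/6}.$$

*Proof.* All measures involved are almost surely finite on $[0,T]\times\mathbb R^d$. By bounded pointwise approximation and Fatou's lemma, we may assume that $\varphi$ is smooth with compact support. Put $c_0=\sigma_k^2+\sigma_l^2$.

(i) Apply Itô's product rule to $N^k_u(s,x)N^l_u(s,x)$ for $u$ between $(s-\delta)^+$ and $(s-\delta')^+$, and integrate against $\psi$. The stochastic Fubini theorem gives
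$$I^{\delta'}_{kl}(\psi)-I^\delta_{kl}(\psi)=\int_0^T\!\!\int F_k\,dM^k+\int_0^T\!\!\int F_l\,dM^l,\tag{5.8}$$
where
$$F_k(u,y)=\int_{u+\delta'}^{u+\delta}e(s)\,P^k_{s-u}\big(\varphi N^l_u(s,\cdot)\big)(y)\,ds,$$
and $F_l$ is obtained by exchanging $k$ and $l$. We have
$$|F_k(u,y)|\le\int_{\delta/2}^\delta P_{c_0a}X^l_u(y)\,da\le C\delta\,P_{c_0\delta}X^l_u(y),$$
and similarly for $F_l$. By the Burkholder–Davis–Gundy inequality and Lemma 5.3 with $n=0$, each integral in (5.8) has absolute $3/2$-moment at most $C\delta^{1/4}$. This proves (i).

(ii) By (i) and repeated halving of $\delta$, it suffices to treat $\delta\in[2\varepsilon,4\varepsilon]$. Times $s<\varepsilon$ contribute nothing to $J^\varepsilon_{kl}(\psi)$, and at most $C\varepsilon$ in absolute value to $I^\delta_{kl}(\psi)$.

For $s\ge\varepsilon$ we have $(s-\delta)^+\le s_\varepsilon$. Use the product rule between these two times. Between $s_\varepsilon$ and $s$, use (3.1) started at time $s_\varepsilon$, with the test function $\varphi N^l_{s_\varepsilon}(s,\cdot)$, which is known at that time. After integration in $s$, the remaining part of $J^\varepsilon_{kl}(\psi)-I^\delta_{kl}(\psi)$ has the form of the right-hand side of (5.8), with
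$$F_k(u,y)=\int_{u\vee\varepsilon}^{u+\delta}e(s)\,P^k_{s-u}\big(\varphi N^l_{u\wedge s_\varepsilon}(s,\cdot)\big)(y)\,ds,$$
$$F_l(u,y)=\int_{u\vee\varepsilon}^{u+\delta}e(s)\,\mathbf 1_{\{u\le s_\varepsilon\}}\,P^l_{s-u}\big(\varphi N^k_u(s,\cdot)\big)(y)\,ds.$$

Define $\theta_n$ with mesh $\varepsilon$. In the first integral, $u\wedge s_\varepsilon$ is one of $\theta_0(u),\theta_1(u),\theta_2(u)$, and $s-(u\wedge s_\varepsilon)\in[\varepsilon,4\varepsilon]$. In the second, $s-u\in[\varepsilon,4\varepsilon]$ wherever the indicator is nonzero. Therefore
$$|F_k(u,y)|\le C\varepsilon\sum_{n=0}^2P_{4c_0\varepsilon}X^l_{\theta_n(u)}(y),\qquad|F_l(u,y)|\le C\varepsilon\,P_{4c_0\varepsilon}X^k_u(y).$$
Lemma 5.3 now gives the result as in (i). ∎

## 6. Existence and nonexistence for networks

### 6.1. Proof of Theorem 2.5

In Steps 1–3 we work under the assumptions of part (i).

*Step 1. Properties of an arbitrary solution.* The measure $I^T_{kl}$ is deterministic on $[0,T]\times\mathbb R^d$. Summing Proposition 5.4(i) over dyadic scales shows that $I^\delta_{kl}(t,\varphi)$ lies in $L^{3/2}$ and converges there as $\delta\downarrow0$, uniformly in $t\le T$.

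Each map $t\mapsto I^\delta_{kl}(t,\varphi)$ is continuous in $L^{3/2}$ by dominated convergence, and hence so is the limit. By (3.4), $L^\delta_{kl}(t,\varphi)$ has the same limit for $t<T$. The two factors in (3.3) are values of orthogonal square-integrable martingales, so their product has mean $m_km_l$. This gives the stated mean.

*Step 2. Tightness.* Consider the $\varepsilon$-systems along a sequence $\varepsilon\downarrow0$, and let $\gamma_{kl}>0$. Proposition 5.4(ii) with $\delta=T$ and the Burkholder–Davis–Gundy inequality give
$$\sup_\varepsilon\mathbb E\big[J^\varepsilon_{kl}(T,1)^{3/2}\big]<\infty,\qquad\sup_\varepsilon\mathbb E\Big[\sup_{t\le T}|M^j_t(\varphi)|^3\Big]<\infty\tag{6.1}$$
for every type $j$ and $\varphi\in C_b^\infty$.

We next bound the modulus of continuity of $J^\varepsilon_{kl}(\cdot,1)$. Divide $[0,T]$ into finitely many intervals $E_i$ of length at most $h$. For $\delta\in[2\varepsilon,T]$ put
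$$D_i=(J^\varepsilon_{kl}-I^\delta_{kl})(E_i\times\mathbb R^d).$$
Apply Proposition 5.4(ii) with $\varphi=1$ and $e=\sum_i\pm\mathbf 1_{E_i}$, and average over all choices of signs. By Jensen's inequality, the average of $|\sum_i\pm D_i|^{3/2}$ is at least $\max_i|D_i|^{3/2}$. Hence
$$\mathbb E\big[\max_i|D_i|\big]\le C\delta^{1/6},$$
with a constant that does not depend on the partition.

Directly from (3.3),
$$I^\delta_{kl}(E_i\times\mathbb R^d)\le Ch\Big(1+\delta^{-d/2}\sup_{t\le T}X^k_t(1)\,\sup_{t\le T}X^l_t(1)\Big).$$
Together with (6.1), this gives
$$\limsup_{\varepsilon\downarrow0}\mathbb E\Big[\max_iJ^\varepsilon_{kl}(E_i\times\mathbb R^d)\Big]\le C\delta^{1/6}+Ch(1+\delta^{-d/2}).$$
Let $h\downarrow0$ and then $\delta\downarrow0$. It follows that the nondecreasing processes $J^\varepsilon_{kl}(\cdot,1)$ are tight in $C(\mathbb R_+,\mathbb R)$.

For $\varphi\in C_b^\infty$, the increments of $J^\varepsilon_{kl}(\cdot,\varphi)$ and of $[M^k(\varphi)]$ are dominated by a constant times sums of increments of these processes. So both are tight. By the Dubins–Schwarz theorem, $M^k(\varphi)$ is tight as well. The drift in (1.2) has Lipschitz constant at most $C\|\Delta\varphi\|_\infty\sup_{t\le T}X^k_t(1)$ on $[0,T]$. Thus $X^k(\varphi)$ is tight.

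Finally, let $\chi_R$ be smooth with values in $[0,1]$, equal to $0$ for $|x|\le R$ and to $1$ for $|x|\ge2R$, and with $|\Delta\chi_R|\le CR^{-2}$. Put $\omega_R=\int_0^T\!\int\chi_Rm_k\,dx\,ds$, which tends to zero as $R\to\infty$. By (5.3), (1.2) and Doob's inequality,
$$\mathbb E[J^\varepsilon_{kl}(T,\chi_R)]\le b\,\omega_R,\qquad\mathbb E\Big[\sup_{t\le T}X^k_t(\chi_R)\Big]\le\mu_k(\chi_R)+CR^{-2}+C\omega_R^{1/2}.$$

By Jakubowski's criterion [14, Theorem II.4.1], a sequence of continuous $M_F$-valued processes is tight if its mass outside large compact sets is uniformly small in probability on bounded time intervals, and its integrals against a separating class containing $1$ are tight. We have verified both conditions. Hence $(X^k,J^\varepsilon_{kl})$ is tight.

*Step 3. Identification of the limit.* Let $(X^k,L_{kl})$ be a weak limit point, with the filtration that it generates. Its paths are continuous, and each $L_{kl}$ is an increasing process. In the $\varepsilon$-systems, the processes $M^k(\varphi)$ and
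$$M^k_t(\varphi)M^l_t(\varphi')-\mathbf 1_{\{k=l\}}\sum_j\gamma_{kj}J^\varepsilon_{kj}(t,\varphi\varphi')$$
are martingales. They are continuous functionals of the paths, and by (6.1) they are uniformly integrable at each fixed time. The martingale property therefore passes to the limit, and (1.4) holds.

It remains to show that $L_{kl}$ is the collision local time. For fixed $\delta$, the variable $I^\delta_{kl}(t,\varphi)$ is a continuous functional of $X$. Proposition 5.4(ii) and Fatou's lemma give, for the limit process,
$$\|L_{kl}(t,\varphi)-I^\delta_{kl}(t,\varphi)\|_{L^{3/2}}\le C\|\varphi\|_\infty\,\delta^{1/6},\qquad t\le T.$$
Apply this at time $t+\delta$. By (3.4) and the continuity of $L_{kl}$, we obtain $L^\delta_{kl}(t,\varphi)\to L_{kl}(t,\varphi)$ in probability for $t<T$. Since $T$ is arbitrary, $X$ solves $\mathrm{CBN}(\gamma)_\mu$. This proves (i).

*Step 4. Proof of* (ii). Let $d=3$, let $\gamma$ have a mutual pair, and suppose that $X$ is a solution. For every mutual pair $\{k,l\}$, both $\Lambda_k$ and $\Lambda_l$ dominate $(\gamma_{kl}\wedge\gamma_{lk})L_{kl}$. By Theorem 2.3, $L_{kl}=0$ for all these pairs.

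Hence $X$ also solves the network obtained by setting $\gamma_{kl}=\gamma_{lk}=0$ for every mutual pair. The new network has no mutual pair. Step 1 applies to it and to any two distinct types, whether or not one catalyses the other. For a mutual pair of the original network it gives
$$\mathbb E[L_{kl}(1,1)]=\int_0^1\!\!\int m_km_l\,dx\,ds>0,$$
a contradiction. ∎

### 6.2. Proof of Proposition 2.6

Suppose that such a solution exists. Then Lemma 3.1(c) applies. By Lemma 3.2 and Hölder's inequality, each collision local time $L$ in (1.4) and its approximations $I^\delta$ satisfy
$$\mathbb E[WL(\psi)]=\lim_{\delta\downarrow0}\mathbb E[WI^\delta(\psi)]<\infty\tag{6.2}$$
for nonnegative $W\in L^3$ and admissible $\psi\ge0$.

If $j=k$, then $\{k,l\}$ is a mutual pair and Theorem 2.3 gives $L_{kl}=0$. But (6.2) with $W=1$ gives $\mathbb E[L_{kl}(1,1)]>0$. So we may assume that $k,l,j$ are distinct. We repeat the recursion of Section 5.2 with lower bounds.

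For an observable $\xi$ of type $k$, equality in Lemma 3.1(a) and (6.2) give
$$\mathbb E[\xi\Lambda_l(\psi)]\ge\gamma_{lj}\,\xi_0\iint\psi\,m_lm_j\,dz\,dv.$$
Put
$$H_c(s,y;t,x)=\int_0^c\!\!\int p^l_{s-v}(y-z)\,p^l_{t-v}(x-z)\,m_l(v,z)m_j(v,z)\,dz\,dv.$$
For $0\le c<s\le a<t\le3$, equality in Lemma 3.1(b) now yields
$$\mathbb E\big[N^k_c(s,y)N^l_c(s,y)N^l_a(t,x)\big]\ge\gamma_{lj}\,m_k(s,y)\,H_c(s,y;t,x).$$

Take $c=(s-\delta)^+$, integrate against $\psi(s,y)=\mathbf 1_{\{s\le a\}}p^k_{t-s}(x-y)$, and let $\delta\downarrow0$. By (6.2) and monotone convergence,
$$\mathbb E[N^l_a(t,x)\Lambda_k(\psi)]\ge\gamma_{kl}\gamma_{lj}\int_0^a\!\!\int p^k_{t-s}(x-y)\,m_k(s,y)\,H_s(s,y;t,x)\,dy\,ds.$$

The variable $\Lambda_k(\psi)$ is the cross-variation of the observables with final values $X^k_3(1)$ and $N^k_a(t,x)$. By equality in Lemma 3.1(b), the left-hand side is therefore at most $\mathbb E[X^k_3(1)N^k_a(t,x)N^l_a(t,x)]$. Take $a=(t-\delta)^+$, integrate over $t\le3$ and $x$, and let $\delta\downarrow0$ once more. We obtain
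$$\infty>\mathbb E[X^k_3(1)L_{kl}(3,1)]\ge\gamma_{kl}\gamma_{lj}\int_0^3\!\!\int_0^t\!\iint p^k_{t-s}(x-y)\,m_k(s,y)\,H_s(s,y;t,x)\,dx\,dy\,ds\,dt.$$

Insert the definition of $H_s$, write $h=t-v$, and restrict the integration to
$$v\in[1,2],\quad|z|\le1,\quad h\le1,\quad s-v\in[h/3,2h/3],\quad|x-z|\vee|y-z|\le\sqrt h.$$
On this set $m_k$, $m_l$ and $m_j$ are bounded below. Each of the three heat kernels is at least a constant times $h^{-d/2}$. The variables $(s,x,y)$ range over a set of volume proportional to $h^{1+d}$. The right-hand side is thus at least a positive constant times
$$\int_0^1h^{1-d/2}\,dh,$$
which is infinite for $d\ge4$. This contradiction completes the proof. ∎
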